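\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}^2}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Int}{int}

\title{Disk pushing, handle pushing and centralizers of surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\noindent For a compact oriented surface $S$, let $\Diff^2(S)$ be the group of orientation-preserving $C^2$ diffeomorphisms that restrict to the identity on $\partial S$, and let $\Mod(S)$ be its group of components. A homomorphism $G\to\Mod(S)$ is {\em realized by $C^2$ diffeomorphisms} if it lifts to $\Diff^2(S)$. The generalized Nielsen realization problem asks which homomorphisms are realized. When $S$ is closed of genus at least $2$ and $G=\pi_1(M)$, a lift exists exactly when the corresponding $S$-bundle over $M$ is {\em flat}, i.e.\ has a $C^2$ foliation complementary to the fibers.

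Let $\Sigma$ be a closed surface of genus at least $2$, and let $\Sigma^\circ$ be the complement of an open disk in it. Sliding the disk around $\Sigma$ defines the {\em disk-pushing} homomorphism
$$\pi_1(T^1\Sigma)\to\Mod(\Sigma^\circ).$$
If $S$ is obtained by capping $\Sigma^\circ$ with a surface of positive genus, the composite $\pi_1(T^1\Sigma)\to\Mod(S)$ is the {\em handle-pushing} homomorphism. Bestvina--Church--Souto \cite{BCS} proved that pushing a {\em point} is not realized by diffeomorphisms. Their obstruction is an Euler class, which vanishes once the point is replaced by a disk. Mann and Tshishiku ask whether disk pushing and handle pushing are realized by diffeomorphisms \cite[Questions 2.8 and 2.9]{MT}. We answer both questions in the negative.

\begin{theorem}[Disk and handle pushing]\label{thm:push}
Neither the disk-pushing nor the handle-pushing homomorphism is realized by $C^2$ diffeomorphisms. The same is true of their restrictions to any subgroup of finite index.
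\end{theorem}

\noindent This is a consequence of a statement about an arbitrary diffeomorphism $T$ and its centralizer $Z(T)$ in $\Diff^2(S)$, which we prove in Section \ref{sec:proof}.

\begin{theorem}\label{thm:main}
Let $S$ be a closed oriented surface of genus at least $2$, and let $T\in\Diff^2(S)$ have infinite order in $\Mod(S)$. Then $T$ has infinite order in the abelianization of $Z(T)$.
\end{theorem}

\noindent In the language of bundles we obtain the following.

\begin{corollary}\label{cor:flat}
Let $M$ be an oriented circle bundle of nonzero Euler number over a closed oriented surface. If a bundle over $M$ with fiber a closed oriented surface of genus at least $2$ is flat, then its monodromy along the circle fibers has finite order.
\end{corollary}

Theorem \ref{thm:main} is false for centralizers taken in $\Mod(S)$, as handle pushing shows. This is the reason that mapping class groups of genus at least $3$ do not act properly by semisimple isometries on CAT(0) spaces; see \cite[II.6.12 and II.7.26]{BH}. Thus, in this respect, surface diffeomorphisms behave like hyperbolic isometries while mapping classes do not. \\

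\noindent\textbf{Remark:} For $T$ of positive entropy, Theorem \ref{thm:main} follows from Katok's theorem by an argument of Franks--Handel \cite[Proposition 17.1]{FH2}, which we recall in Lemma \ref{lem:entropy}. The new case is that of a Dehn twist or multitwist. Markovic \cite{Mk} introduced the idea of studying a lift of a Dehn twist on an invariant annulus. Chen--Markovic \cite{CM} combined it with the Poincar\'e--Birkhoff theorem to show that the Torelli group is not realized by area-preserving homeomorphisms. Without an invariant area, a twist can carry an annulus from one end to the other with no recurrence at all, and most of our work concerns this possibility. Section \ref{sec:compare} contains further comparisons. \\

The paper is organized as follows. Section \ref{sec:basic} collects known results and reduces Theorem \ref{thm:main} to the case of a multitwist $T$ that is a product of commutators in its centralizer. We then pass to the annular cover of a twisting curve. In Section \ref{sec:lift} we use the Milnor--Wood inequality to find a lift $F$ of a power of $T$ that moves the two boundary lines in opposite directions and has no fixed point. In Section \ref{sec:annulus} we produce an open annulus $B$, invariant under a finite-index subgroup of the centralizer, on which every orbit runs from one end to the other and across which the twisting takes place.

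In Section \ref{sec:proof} we find an element $g$ of the centralizer that has an attracting strip and a repelling strip in $B$. It contracts area at its fixed points in the first strip and expands area at its fixed points in the second. Because of the twisting, the two strips spiral into one end of $B$. There the fixed points of $g$ accumulate along a center manifold, which would have to cross from one strip into the other. This gives the contradiction. \\

\noindent\textbf{Remark:} We use the $C^2$ hypothesis chiefly through Katok's theorem. We do not decide whether disk pushing and handle pushing are realized by $C^1$ diffeomorphisms or by homeomorphisms.

\section{Basic facts about circle actions and centralizers}\label{sec:basic}

\noindent Suppose a group $G$ acts on $\R$ by increasing homeomorphisms and a central element $\sigma$ acts without fixed points. Let $\tau$ be the translation number, normalized by $\tau(\sigma)=1$. It is invariant under conjugation and additive on commuting elements. By the Milnor--Wood inequality, $|\tau|\le 2h$ on a product of $h$ commutators. For the next theorem see \cite{Mg} and \cite[\S5.2]{Gh}.

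\begin{theorem}[Margulis, Ghys]\label{thm:MG}
One of the following holds.
\begin{enumerate}
\item $G$ preserves a probability measure on $\R/\sigma$, and $\tau$ is a homomorphism.
\item There is a second action of $G$ on $\R$, commuting with the integer translations, and a continuous monotone equivariant map $\kappa$ from the first action to the second. In the second action $\sigma$ is translation by an integer $d\ge1$. The action on $X=\R/\Z$ is {\em strongly proximal}: for any nondegenerate arcs $I,J$, some element maps $X\setminus J$ into $I$. Central elements of $G$ act trivially on $X$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Katok \cite{Ka}]\label{thm:katok}
If an ergodic measure of a $C^2$ diffeomorphism of a closed manifold has no zero Lyapunov exponent, then each neighborhood of its support contains a hyperbolic periodic orbit. A $C^2$ diffeomorphism of a closed surface with positive entropy has a hyperbolic periodic saddle.
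\end{theorem}

We also use three classical facts.
\begin{itemize}
\item (Ruelle \cite{Ru}) An ergodic measure of positive entropy for a $C^1$ self-map of a closed manifold has a positive exponent.
\item (Atkinson \cite{At}) For an ergodic system, an integrable function of mean zero and a set of positive measure, there are returns to the set at which the Birkhoff sum is arbitrarily small.
\item (Brouwer) An orientation-preserving homeomorphism of the plane with a nonwandering point has a fixed point.
\end{itemize}
Finally, for a diffeomorphism of a closed surface,
\begin{equation}\label{eq:finite}
\begin{array}{l}\text{the fixed points with a prescribed pair of eigenvalues,}\\ \text{neither equal to $1$, form a finite set.}\end{array}
\end{equation}
Indeed, this set is closed and each of its points is isolated.

\begin{lemma}\label{lem:transfer}
Let $t$ be central in $G$ and let $G'$ have finite index in $G$. If a nonzero power of $t$ lies in $[G,G]$, then a nonzero power lies in $[G',G']$.
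\end{lemma}

\begin{proof}
Otherwise some homomorphism $G'\to\Q$ is nonzero on a power $t^m\in G'$. Its transfer to $G$ takes $[G:G']$ times that value on the central element $t^m$.
\end{proof}

From now until the end of Section \ref{sec:proof}, we assume that $T$ is a counterexample to Theorem \ref{thm:main}.

\begin{lemma}\label{lem:entropy}
$T$ has zero topological entropy.
\end{lemma}

\begin{proof}
If not, some $T^m$ has a fixed saddle. By (\ref{eq:finite}), its stabilizer has finite index in $Z(T)$. The stabilizer preserves the unstable line, and the logarithm of the expansion on this line is a homomorphism that is nonzero on $T^m$. This contradicts Lemma \ref{lem:transfer}.
\end{proof}

Hence the class of $T$ has no pseudo-Anosov component \cite[Expos\'e 10]{FLP}. Let $\Gamma$ be the subgroup of $Z(T)$ acting trivially on $H_1(S;\Z/3)$. After replacing $T$ by a power, we may assume that $T$ is isotopic to a nontrivial multitwist and that
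$$T=[a_1,b_1]\cdots[a_h,b_h],\qquad a_i,b_i\in\Gamma .$$
Choose a maximal multicurve $\mathcal C$ that is $\Gamma$-invariant up to isotopy and contains the twisting curves. By \cite{Iv}, $\Gamma$ preserves each curve of $\mathcal C$ with its orientation, and each complementary piece. Moreover, the group induced on a piece is either virtually cyclic or contains two independent pseudo-Anosov classes. Fix a twisting curve $c$.

Give $S$ a hyperbolic metric, and let $\sigma\in\pi_1(S)$ be a deck transformation of $\HH$ corresponding to $c$. Let $\wt A$ be the closed disk with the two fixed points of $\sigma$ removed. It is a closed strip, and $A=\wt A/\sigma$ is a closed annulus. Projection to the axis of $\sigma$ gives a continuous function $x$ on $\wt A$ with $x\circ\sigma=x+1$, and $x$ is Lipschitz on $\HH$.

Let $\wt\Gamma$ consist of the lifts to $\HH$ of elements of $\Gamma$ that commute with $\sigma$. It is a central extension of $\Gamma$ by $\langle\sigma\rangle$. It acts on $\wt A$, and $\Gamma$ acts on $A$ preserving each boundary circle. Put $\wt T=\prod[\wt a_i,\wt b_i]$ for any lifts $\wt a_i,\wt b_i\in\wt\Gamma$. A conjugate of $\wt T$ has the form $\wt T\sigma^k$ and has the same translation number as $\wt T$ on a boundary line, so $k=0$. Thus $\wt T$ is central.

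\section{The lift $F$}\label{sec:lift}

\noindent A {\em $\wt\Gamma$-line} is an action of $\wt\Gamma$ on $\R$ by increasing homeomorphisms in which $\sigma$ has no fixed point. The two boundary lines of $\wt A$ are examples. The translation numbers of $\wt T$ on them are integers, and they differ by the exponent of the twist about $c$. Call the boundary lines {\em left} and {\em right}, and replace $\sigma$ by $\sigma^{-1}$ if necessary, so that these numbers satisfy $\tau_{\rm left}>\max(0,\tau_{\rm right})$.

\begin{lemma}\label{lem:F}
There is an element $F=\wt T^q\sigma^{-p}$, $q\ge1$, with the following properties.
\begin{enumerate}
\item $\tau(F)$ is positive on the left boundary line and negative on the right one.
\item On every $\wt\Gamma$-line, $\tau(F)$ is a nonzero rational number.
\item If $\tau(F)>0$ on a $\wt\Gamma$-line, then $\Gamma$ preserves no probability measure on the quotient circle.
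\end{enumerate}
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:MG} to a $\wt\Gamma$-line. In case (1), $\tau(\wt T)=0$. In case (2), $\wt T$ is translation by an integer $j$ in the second action, $|j|\le2h$, and $\tau(\wt T)=j/d$. So $\tau(\wt T)$ always lies in the set $\{j/d: |j|\le 2h,\ d\ge1\}$, which accumulates only at $0$. Choose $p/q$ outside this set and strictly between $\max(0,\tau_{\rm right})$ and $\tau_{\rm left}$.
\end{proof}

Let $f$ be the homeomorphism of $A$ covered by $F$. It has zero entropy. Indeed, an ergodic measure on a boundary circle has zero entropy, and one in the interior projects to $S$ by a countable-to-one map, which preserves entropy.

\begin{proposition}\label{prop:nofix}
$F$ has no fixed point in $\wt A$.
\end{proposition}

\begin{proof}
Suppose the fixed set $\wt P$ is nonempty. Its image $P$ is a compact $\Gamma$-invariant subset of $\Int A$. We construct a $\wt\Gamma$-line on which $\tau(F)=0$, contrary to Lemma \ref{lem:F}.

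Let $U$ be the component of $\Int A\setminus P$ that contains an open collar of the left boundary, and let $\wt U\subset\HH$ be its preimage. Uniformize $\wt U$ by the unit disk $\mathbb D$, and fix a lift of the preimage of the collar. Each element of $\wt\Gamma$ has a unique lift to $\mathbb D$ that preserves the germ of this lifted collar. These lifts are quasiconformal, so they extend to $\partial\mathbb D$. The lift of $\sigma$ is a hyperbolic element of $\pi_1(U)$. Its fixed points cut $\partial\mathbb D$ into two open arcs, one of which corresponds to the left boundary. The other, $\Lambda$, is a $\wt\Gamma$-line. It contains the fixed points of all elements of $\pi_1(U)\setminus\langle\sigma\rangle$. \\

\noindent\textbf{Case 1: $U$ is an annulus.} Then $\Lambda$ is the line of prime ends at the right end of $U$. An arc in $\wt U$ landing at a point $z\in\wt P$ determines $\xi\in\Lambda$. Every $F^n\xi$ is also determined by an arc landing at $z$. If $\tau(F)\neq0$ on $\Lambda$, then for a suitable $n\in\Z$ the points $\xi,\sigma\xi,F^n\xi,\sigma F^n\xi$ occur in this order. A cross-cut from $\xi$ to $F^n\xi$ closes up to a Jordan curve through $z$. Its image under $\sigma$ passes through $\sigma z\ne z$, and the two curves have odd intersection number. This is impossible in the plane. \\

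\noindent\textbf{Case 2: $U$ is not an annulus.} We first isotope $f$ to the identity near $P$, as in \cite{Ha,FH1}. Use Fermi coordinates about the axis of $\sigma$. At an accumulation point of $\wt P$, the derivative $DF$ has eigenvalue $1$ and positive determinant, so $(1-t)\,{\rm Id}+t\,DF$ is invertible for $t\in[0,1]$. Hence the straight-line homotopy from the identity to $F$ descends to an isotopy through embeddings of a neighborhood of the accumulation set of $P$. This isotopy fixes the points of $P$. Cut off its generating vector field, and treat the finitely many remaining isolated points of $P$ separately. We obtain a compactly supported isotopy, relative to $P$, from $f$ to a homeomorphism $\varphi$ that is the identity near $P$.

Choose a compact subsurface that is a neighborhood of $P$, on which $\varphi$ is the identity, and each of whose components meets $P$. Let $Y$ be the component of its complement in $\Int A$ that contains the left end. Then $\varphi(Y)=Y$ and $\pi_1(Y)$ injects into $\pi_1(U)$. If the neighborhood is small enough, then $\chi(Y)<0$. Choose one point of $P$ in each disk component of $\Int A\setminus Y$, forming a finite set $P_0$. The inclusion $Y\subset\Int A\setminus P_0$ is a homotopy equivalence.

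Since $f$ has zero entropy, its class relative to $P_0$ has no pseudo-Anosov component. So some $\varphi^m|_Y$, $m\geq 1$, is isotopic to a possibly trivial multitwist. The piece of $Y$ containing the left end is planar and has at least three ends, of which at most two are essential in $A$. Let $w\in\pi_1(Y)$ be a loop in this piece around an inessential end. For some $k$, the lift to $\mathbb D$ of $G=F^m\sigma^k$ commutes with $w$. It therefore has a fixed point in $\Lambda$, and $m\tau(F)+k=0$.

Now $w$ lifts to a closed loop in $\wt U$ whose homotopy class is fixed by $G$. This loop winds once around some $z\in\wt P$ and does not wind around $\sigma^jz$ for $j\ne0$. As $Gz=\sigma^kz$, we get $k=0$. Hence $\tau(F)=0$.
\end{proof}

\section{An invariant wandering annulus}\label{sec:annulus}

\noindent In this section {\em measure} means ergodic $f$-invariant probability measure on $A$. Its {\em rotation number} is the mean of $x\circ F-x$. The action of $\Gamma$ preserves rotation numbers. By Proposition \ref{prop:nofix} and the results of Atkinson and Brouwer, the rotation number is never zero. We call a measure {\em positive} or {\em negative} accordingly.

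A {\em free curve} is an essential simple closed curve $C\subset\Int A$ disjoint from $f(C)$. Its left and right sides are the closed annuli containing the left and right boundary circles. One side is mapped into its own interior by $f$, and the other by $f^{-1}$. In particular, the support of each measure lies strictly on one side.

We use the following theorem; see also \cite[\S4]{LT}.

\begin{theorem}[Le Calvez \cite{LC}]\label{thm:LC}
Let $F$ be an orientation-preserving homeomorphism of $\R^2$ without fixed points that commutes with a nontrivial translation $\sigma$. Then there is a $\sigma$-invariant oriented topological foliation of $\R^2$ such that each leaf is disjoint from its image under $F$, and each point $z$ is joined to $F(z)$ by a path positively transverse to the foliation.
\end{theorem}

\begin{lemma}\label{lem:layers}
There are a free curve $C$ and a closed annulus $V$ with left boundary $C$ such that:
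\begin{enumerate}
\item the right boundary $C'$ of $V$ is a free curve or the right boundary of $A$;
\item every measure to the left of $C$ is positive;
\item $V$ carries a measure, and every measure in $V$ is negative.
\end{enumerate}
\end{lemma}

\begin{proof}
The argument follows the proof of the Poincar\'e--Birkhoff theorem in \cite{LC}. Attach a half-infinite collar to each boundary circle of $A$, and extend $f$ over the collars as a product. Theorem \ref{thm:LC} gives a nonsingular foliation of this open annulus. Its closed leaves are essential and are disjoint from their images.

They also lie in $\Int A$. Indeed, $f$ has fixed points on each boundary circle, and these lie on rays of fixed points going out to the corresponding end. Every orbit in a closed collar is asymptotic in both directions to such fixed points. An orbit that meets a closed leaf, on the other hand, passes from one side of it to the other.

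Let $\Omega$ be the nonwandering set of $f|_A$. The endpoints of a positively transverse path can be perturbed freely, so each point of $\Omega$ lies on a positively transverse loop. Such a loop has nonzero degree in the annulus, since a transverse loop in the plane would cross a leaf in only one direction. Loops with degrees of opposite signs are disjoint, since otherwise we could concatenate multiples of them to a loop of degree zero. Thus $\Omega=\Omega_+\sqcup\Omega_-$ according to the sign of the degree. Both parts are open in $\Omega$, hence compact. Generic points of positive and negative measures lie in $\Omega_+$ and $\Omega_-$ respectively.

We claim that any point of $\Omega_+$ is separated from any point of $\Omega_-$ by a closed leaf. Take transverse loops through the two points, with multiplicities making the total degree zero. The winding number of this cycle vanishes near both ends, is nonzero between the two loops, and is monotone along leaves. So some half-leaf stays in a relatively compact set where the winding number is nonzero. By Poincar\'e--Bendixson it accumulates on a closed leaf. This leaf misses the loops, because its algebraic intersection with each is zero. The winding number on it is nonzero, so it separates them.

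By compactness, finitely many closed leaves separate all such pairs. They cut $A$ into annuli, none of which carries measures of both signs. The leftmost annulus carries a positive measure and the rightmost a negative one. Let $V$ be the first annulus from the left that carries a negative measure.
\end{proof}

\begin{lemma}\label{lem:order}
Suppose two measures have different rotation numbers and are separated by each of two free curves. Then they lie in the same left-to-right order with respect to both curves.
\end{lemma}

\begin{proof}
Identify $\wt A$ with $\R\times[-1,1]$. Let $F_t$ be a $\sigma$-equivariant isotopy from the identity to $F$. For $z\neq z'$, let $W(z,z')$ be the change in angle of $F_tz-F_tz'$ over $t\in[0,1]$. It does not depend on the isotopy: two choices differ by a continuous $2\pi\Z$-valued function that vanishes when $z$ and $z'$ are far apart.

Take lifts $z,z'$ of generic points of the two measures, with $z$ belonging to the larger rotation number, and set
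$$\theta=\sum_{n\in\Z}W(F^nz,F^nz').$$
The first coordinate of $F^nz-F^nz'$ tends to $\pm\infty$ as $n\to\pm\infty$, so the sum converges. Conjugating by a homeomorphism of $A$ isotopic to the identity changes the partial sums by boundary terms that tend to zero. Changing $f$ by an isotopy that fixes both orbits does not change them at all.

Given a free curve separating the measures, conjugate so that it is the circle at height $0$. The annulus between this circle and its image misses both supports. We may therefore isotope $f$, fixing both orbits, until it preserves the circle, and then choose $F_t$ to preserve its lift. The second coordinate of the difference vector now has constant sign. So $\theta=\pm\pi$, and the sign records the order of the two measures.
\end{proof}

Replacing $(F,\sigma,x)$ by $(F^{-1},\sigma^{-1},-x)$ changes no translation or rotation number. We may therefore assume that $f(C)$ is to the right of $C$. Let $K_-$ and $K_+$ be the maximal invariant subsets of the left and right sides of $C$, and put
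$$B=A\setminus(K_-\cup K_+).$$
This is the union of the iterates of the annulus between $C$ and $f(C)$. It is an open annulus on which $f$ acts freely and properly, moving every point toward the right end. Let $\overline B$ be its compactification by prime ends, and let $\wt B\subset\HH$ be its preimage. Choose a continuous function $y$ on the universal cover of $\overline B$ with $y\circ\sigma=y+1$. Let $\wt C$ denote the preimage of $C$.

\begin{proposition}\label{prop:B}
The annulus $B$ has the following properties.
\begin{enumerate}
\item $B$ is $\Gamma$-invariant, so its two lines of prime ends are $\wt\Gamma$-lines.
\item $\tau(F)>0$ on the left one and $\tau(F)<0$ on the right one.
\item There is a constant $k_0$ such that, on any path in $\wt B$ to the right of $\wt C$, the oscillation of $y$ exceeds the oscillation of $x$ by at most $k_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
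(1) Let $\gamma\in\Gamma$. The curve $\gamma C$ is free, it is moved to the right by $f$, and all measures on its left are positive. Suppose a measure $\mu$ lies to the left of $\gamma C$ and to the right of $C$. Being positive, $\mu$ lies to the right of $C'$. A measure in $V$ is negative, so it lies to the right of $\gamma C$ and to the left of $C'$. This contradicts Lemma \ref{lem:order}. Applying the same argument to $\gamma^{-1}$, we see that $C$ and $\gamma C$ have the same measures on each side.

The intersection of $K_+$ with the left side of $\gamma C$ is compact and is mapped into itself by $f^{-1}$. It carries no measure, so it is empty. Hence $K_+\subset\gamma K_+$. Similarly $K_-\subset\gamma K_-$, and (1) follows.

(2) Since $V$ carries a measure, it meets $K_+$. Choose an arc in $V$ from $C$ to $K_+$ whose interior misses both sets. Let $\alpha$ be a lift of this arc, and let $\xi$ be the prime end at which $\alpha$ lands.

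An orbit segment with both ends in $V$ lies in $V$. All measures in $V$ are negative, so by the usual compactness argument there is $\varepsilon>0$ such that $x$ decreases by at least $\varepsilon n$ along any such segment of large length $n$.

The arc $F^{-n}\alpha$ starts to the left of $\wt C$. Let $\alpha_n$ be the part of it after its last intersection with $\wt C$. Every point of $\alpha_n$ that lies over $V$ is carried into $\alpha$ by $F^n$, and so has $x\ge\varepsilon n-O(1)$. For large $n$, it follows that $\alpha_n$ is disjoint from $\alpha$ and starts further along $\wt C$ in the direction of $\sigma$. Both arcs cross the strip between $\wt C$ and the right line of prime ends. Hence $F^{-n}\xi\ge\xi$, and $\tau(F)\le0$ on that line.

For the left line, repeat the argument with the left side of $C$ in place of $V$, with $K_-$ in place of $K_+$, and with $F^n$ in place of $F^{-n}$. This gives $\tau(F)\ge0$. Both inequalities are strict by Lemma \ref{lem:F}. (Compare \cite{Ma}.)

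(3) Both $x$ and $y$ are bounded on $\alpha$. A path to the right of $\wt C$ on which $y$ has oscillation $\Delta$ must meet $\sigma^j\alpha$ for all $j$ in an interval of length $\Delta-O(1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\noindent By Proposition \ref{prop:B} and Lemma \ref{lem:F}, case (2) of Theorem \ref{thm:MG} applies to the left line of prime ends of $B$. Let $\kappa$, $d$ and $X$ be as in that theorem. In the second action $F$ is translation by an integer $j>0$, so
$$F_0=F^d\sigma^{-j}$$
acts trivially there. On the right line of prime ends, $F_0$ has a rational translation number $\beta<0$. The group $\Gamma$ acts by $C^2$ diffeomorphisms on the torus
$$\TT=\wt B/\langle\sigma,F_0\rangle .$$
Since $\sigma$ and $F_0$ are central in $\wt\Gamma$, these diffeomorphisms are isotopic to the identity. We proceed in five steps. \\

\noindent{\em Step 1: Choosing two elements of $\Gamma$.} Let $Q$ be the piece of $S\setminus\mathcal C$ adjacent to the left side of $c$. The limit set of $\pi_1(Q)$ gives a nonempty closed invariant subset of the left boundary circle of $A$. On this subset $\Gamma$ acts through the group it induces on $Q$. If that group were virtually cyclic, it would preserve a probability measure there, contrary to Lemma \ref{lem:F}. So it contains two independent pseudo-Anosov classes.

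Say that $\gamma_1,\gamma_2$ {\em play ping-pong} if there are four disjoint closed arcs $I_1,I_2,J_1,J_2\subset X$ with $\gamma_i(X\setminus\Int J_i)\subset\Int I_i$. A {\em positive word} is a nonempty product of $\gamma_1$ and $\gamma_2$.

\begin{lemma}\label{lem:words}
There are $\gamma_1,\gamma_2\in\Gamma$ that play ping-pong, such that every positive word is pseudo-Anosov on $Q$ and has rational rotation number on the right circle of prime ends of $B$.
\end{lemma}

\begin{proof}
We start with a finite-set argument in the spirit of \cite{AMS}. Fix four disjoint closed arcs $I_1,I_2,J_1,J_2$. Also fix two disjoint closed arcs $E_1,E_2$ and three disjoint closed arcs $E_1',E_2',E_3'$. By strong proximality, there are $u_{i,n},v_{i,m}\in\Gamma$ with
$$v_{i,m}(X\setminus\Int J_i)\subset E_m,\qquad u_{i,n}(X\setminus E_n')\subset\Int I_i .$$
Two disjoint arcs cannot both meet three disjoint arcs. So for each $g\in\Gamma$ there are $m,n$ with $gE_m\cap E_n'=\emptyset$, and then $u_{i,n}\,g\,v_{i,m}$ maps $X\setminus\Int J_i$ into $\Int I_i$.

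The action of $\Gamma$ on the curve complex of $Q$ is non-elementary, and its loxodromic elements are those that are pseudo-Anosov on $Q$ \cite{MM}. Their pairs of fixed points are dense in the square of the limit set, which is perfect. Choose loxodromic elements $g_1,g_2$ such that the four points $u_{i,n}g_i^+$, $v_{i,m}^{-1}g_i^-$ ($i=1,2$) are distinct for every choice of the indices $m,n$ for each $i$. Take $N$ large, and choose the indices for $g=g_i^N$ as above. The two elements $u_{i,n}g_i^Nv_{i,m}$ play ping-pong on $X$. They generate a free group $\Pi$ that is quasi-isometrically embedded in the curve complex of $Q$. Thus every nontrivial element of $\Pi$ is pseudo-Anosov on $Q$.

Now apply Theorem \ref{thm:MG} to the action of $\Pi$ on the right circle of prime ends. If there is an invariant probability measure, let $\gamma_1,\gamma_2$ be noncommuting elements of $[\Pi,\Pi]$. All positive words then have rotation number zero. Otherwise, let $\gamma_1,\gamma_2\in\Pi$ map some arc of the strongly proximal quotient into two disjoint subarcs of itself. They do not commute. Every positive word has a fixed point in the quotient, and hence has rational rotation number.

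Finally, high powers of noncommuting elements of the ping-pong group $\Pi$ play ping-pong on $X$, for new arcs. Replace $\gamma_1,\gamma_2$ by such powers.
\end{proof}

From now on $I_i,J_i$ are ping-pong arcs for the elements in the lemma. \\

\noindent{\em Step 2: Ping-pong on the torus.} Extend $\kappa$ to a continuous function on the universal cover of $\overline B$ with $\kappa\circ\sigma=\kappa+d$. Choose a continuous, $\sigma$-invariant function $\rho\ge0$ on $\wt B$, compactly supported modulo $\sigma$, with $\sum_k\rho\circ F_0^k=1$. For a large integer $n$, put
$$\wt\ell(z)=\sum_k\rho(F_0^kz)\,\kappa(F_0^{k-n}z).$$
Then $\wt\ell\circ F_0=\wt\ell$ and $\wt\ell\circ\sigma=\wt\ell+d$, so $\wt\ell$ descends to a map $\ell:\TT\to X$.

As $n\to\infty$, the point $F_0^{-n}z$ approaches the left line of prime ends, uniformly for $z$ in a compact set. On that line $\kappa$ is equivariant and $F_0$-invariant. So for any fixed $\wt\gamma\in\wt\Gamma$, the difference $\wt\ell(\wt\gamma z)-\wt\gamma\cdot\wt\ell(z)$ tends to zero uniformly on a compact fundamental domain for $\TT$, and hence on $\wt B$.

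Put $L_i=\ell^{-1}(I_i)$ and $R_i=\ell^{-1}(J_i)$, and let $L=L_1\cup L_2$ and $R=R_1\cup R_2$. For $n$ large enough,
\begin{equation}\label{eq:pp}
\gamma_i(\TT\setminus R_i)\subset\Int L_i,\qquad\gamma_i^{-1}(\TT\setminus L_i)\subset\Int R_i .
\end{equation}
Moreover, a lift of $\gamma_i^{\pm1}$ permutes the lifts of these sets in the same pattern as it does the lifts of the corresponding arcs. Fix such an $n$. By (\ref{eq:pp}), every periodic point of a positive word lies in $L$ or in $R$. \\

\noindent{\em Step 3: There are no hyperbolic periodic points.} The next lemma lets us pass between $\wt B$ and $S$.

\begin{lemma}\label{lem:return}
Let $g\in\wt\Gamma$ be pseudo-Anosov on $Q$, and let $H$ be its centralizer in $\pi_1(S)$. For $z\in\wt B$ and a compact set $D\subset\wt B$, the set $HF_0^nz$ meets $D$ for only finitely many $n\ge0$.
\end{lemma}

\begin{proof}
The element $g$ acts on the tree dual to $\mathcal C$ and fixes the edge $e$ given by the axis of $\sigma$. It fixes no other edge at the left endpoint of $e$, since a pseudo-Anosov class of $Q$ preserves no essential arc. It fixes $\delta e$ for all $\delta\in H$, so these edges equal $e$ or lie to its right. Thus $Hz$ is within bounded distance of the right half-plane, and its image in $A$ accumulates only on the right boundary. In particular, only finitely many points of that image are to the left of $C$.

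Since $F_0$ normalizes $H$, the set $HF_0^nz$ meets $D$ exactly when $Hz$ meets $F_0^{-n}D$. For large $n$, the set $F_0^{-n}D$ projects to the left of $C$. Each point of $B$ belongs to only finitely many of these projections.
\end{proof}

We will use the following observation twice. If $g$ fixes both $z$ and $\delta z$, where $\delta\in\pi_1(S)$, then $\delta\in H$. This is because the deck transformations $\delta$ and $g\delta g^{-1}$ agree at $z$. \\

\textbf{Claim 1:} No positive word has a hyperbolic periodic point on $\TT$. \\

\noindent\textbf{Proof of Claim 1:} Otherwise there is $g\in\wt\Gamma$, a lift of a positive word times a power of $F_0$, with a hyperbolic fixed point $z\in\wt B$. Note that $g$ is pseudo-Anosov on $Q$. All the points $F_0^nz$ are fixed by $g$, with the same eigenvalues. By (\ref{eq:finite}), infinitely many of those with $n\geq0$ have the same projection to $S$, and so lie in a single $H$-orbit. This contradicts Lemma \ref{lem:return}. \\

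\noindent{\em Step 4: Controlling the Jacobian.} \\

\textbf{Claim 2:} There is a positive word $\gamma$ such that, whenever $\gamma^kz=z$ with $k\geq1$, we have $\det D\gamma^k(z)<1$ if $z\in L$ and $\det D\gamma^k(z)>1$ if $z\in R$. \\

\noindent\textbf{Proof of Claim 2:} Consider the skew product
$$\Phi(\omega,z)=({\rm shift}(\omega),\gamma_{\omega_0}z)$$
on $\{1,2\}^{\Z}\times\TT$. Let $\Omega_L$ and $\Omega_R$ be the compact sets of points whose full orbits have second coordinate in $L$ and in $R$ respectively. By (\ref{eq:pp}), they contain all periodic orbits. Let $\nu$ be an ergodic measure on $\Omega_L$ projecting to the uniform Bernoulli measure. We show that
\begin{equation}\label{eq:jac}
\int\log\det D\gamma_{\omega_0}(z)\,d\nu<0 .
\end{equation}

Since the $\gamma_i$ are homotopic to the identity, there is a $C^1$ map $\Psi:\TT\to\TT$ equal to $\gamma_i^{-1}$ near $L_i$. On $\Omega_L$ we have $z\in L_{\omega_{-1}}$, so the projection to $\TT$ intertwines $\Phi^{-1}$ with $\Psi$. The itinerary with respect to $\{L_1,L_2\}$ is Bernoulli, so the projected measure has entropy at least $\log2$. By Ruelle's inequality, $\Psi$ has a positive exponent. Hence $\nu$ has a negative exponent along $\TT$.

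The other exponent along $\TT$ must be zero. To see this, realize the shift as Smale's horseshoe in $S^2$. As the $\gamma_i$ are isotopic to the identity, $\Phi$ extends to a $C^2$ skew product on $S^2\times\TT$ whose fiber map is $\gamma_i$ over the $i$th rectangle. If both exponents along $\TT$ were nonzero, Theorem \ref{thm:katok} would give a hyperbolic periodic orbit over the horseshoe, contrary to Claim 1. The integral in (\ref{eq:jac}) is the sum of the two exponents, so (\ref{eq:jac}) holds.

Now take periodic sequences whose orbit measures converge to the Bernoulli measure. Suppose that infinitely many of them are covered by a periodic orbit in $\Omega_L$ with Jacobian at least $1$. A limit of these orbits is an invariant measure on $\Omega_L$, lying over the Bernoulli measure, for which the integral in (\ref{eq:jac}) is nonnegative. Almost every ergodic component also lies over the Bernoulli measure, so this is a contradiction. The same argument applies to $\Phi^{-1}$ on $\Omega_R$. Thus the word spelled by a period of any sufficiently late sequence satisfies the claim. \\

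\noindent{\em Step 5: The contradiction.} Let $\gamma=\gamma_{i_k}\cdots\gamma_{i_1}$ be given by Claim 2. Choose lifts $I,J\subset\R$ of $I_{i_k}$ and $J_{i_1}$, and for $m\in\Z$ put
$$\wt L_m=\wt\ell^{-1}(I+m),\qquad\wt R_m=\wt\ell^{-1}(J+m).$$
These sets are $F_0$-invariant and are compact modulo $F_0$. After replacing $\gamma$ by $\gamma^d$, we can choose a lift $\wt\gamma$ with
$$\wt\gamma(\wt L_m)\subset\Int\wt L_m,\qquad\wt\gamma^{-1}(\wt R_m)\subset\Int\wt R_m\qquad\text{for all }m.$$
Every lift of a periodic point of $\gamma$ lies in the interior of one of the sets $\wt L_m$, $\wt R_m$. \\

\textbf{Claim 3:} Some $g=\wt\gamma^{\,r}F_0^{-s}$, with $r\ge1$, has a fixed point in $\wt B$. \\

\noindent\textbf{Proof of Claim 3:} Take an ergodic measure for $\wt\gamma$ on the compact subset $\wt L_0/F_0$ of the open annulus $\wt B/F_0$. Let $\theta$ be its rotation number, in units of $F_0$. Write $\wt L_0=\bigcup_mF_0^mD$ with $D$ compact. For a generic point $z$ we have $\wt\gamma^nz\in F_0^{m_n}D$, where $m_n/n\to\theta$ as $n\to\pm\infty$.

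Suppose $\theta\ne0$. In one direction of time $m_n\to+\infty$, so the orbit approaches the right line of prime ends. In that direction $y(\wt\gamma^nz)/n$ tends to the translation number of $\wt\gamma$ on that line, which is rational by Lemma \ref{lem:words}. It also tends to $\beta\theta$. So in every case $\theta=s/r$ is rational. By Atkinson's theorem, $\wt\gamma^{\,r}F_0^{-s}$ has a nonwandering point in the plane $\wt B$, and by Brouwer's theorem it has a fixed point. \\

Let $z$ be such a fixed point. If it lies over $R$, replace $g$ by $g^{-1}$ and exchange the roles of $L,I$ and $R,J$. After renumbering, we may assume that $z\in\wt L_0$. By Claims 1 and 2, $Dg(z)$ has determinant less than $1$ and has an eigenvalue of modulus $1$. After squaring $g$, its eigenvalues are $1$ and some $\lambda\in(0,1)$.

Put $z_n=F_0^nz\in\wt L_0$. These are fixed points of $g$ with the same eigenvalues. Let
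$$M=\wt\ell^{-1}\big([\min I-1,\ \max I+1]\big).$$

\textbf{Claim 4:} For large $n$, the union of all paths in $M$ that start at $z_n$ and on which $x$ has oscillation at most $1$ is relatively compact in $\wt B$. \\

\noindent\textbf{Proof of Claim 4:} Write $M=\bigcup_mF_0^mD$ with $D$ compact. Choose $m_0$ such that $F_0^mD$ is to the right of $\wt C$ for $m>m_0$. Since $\beta<0$, the function $y$ tends to $-\infty$ uniformly on $F_0^mD$ as $m\to+\infty$. A path in $M$ can leave $\bigcup_{m>m_0}F_0^mD$ only through the intersection of this set with $\bigcup_{m\le m_0}F_0^mD$, which is compact. Until it does so, Proposition \ref{prop:B}(3) keeps $y$ within $k_0+1$ of $y(z_n)$. For large $n$, the path therefore never reaches that compact set, and it stays in a fixed finite union of the sets $F_0^mD$. \\

Let $\bar g$ be the diffeomorphism of $S$ covered by $g$. Along a subsequence, the projections $\bar z_n\in S$ converge to a fixed point $\bar z$ of $\bar g$ with eigenvalues $1$ and $\lambda$. By the center manifold theorem \cite{Sh}, there is a locally $\bar g$-invariant $C^1$ arc through $\bar z$ that contains all fixed points near $\bar z$. The map $\bar g$ preserves the orientation of this arc.

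Let $W$ be the smallest closed subarc, possibly a point, that contains $\bar z$ and all $\bar z_n$ in the subsequence with $n\ge n_1$. Here $n_1$ is a large index in the subsequence. The endpoints of $W$ are fixed, so $\bar g(W)=W$. Let $\wt W\subset\HH$ be the lift of $W$ through $z_{n_1}$. It is $g$-invariant. If $n_1$ is large enough, then Claim 4 applies to $z_{n_1}$, the oscillation of $x$ on $\wt W$ is at most $1$, and $\det Dg<1$ on $\wt W$.

We show that $\wt W\subset\wt B$. Consider the basin
$$N=\bigcup_{k\ge0}g^{-k}(\Int\wt L_0)\subset\wt B .$$
It is open and $g$-invariant, and it is disjoint from $\wt L_m$ for $m\ne0$. Let $W_1$ be the component of $\wt W\cap N$ that contains $z_{n_1}$. It is $g$-invariant. As it avoids $\wt L_{\pm1}$, it lies in $M$. By Claim 4, its closure lies in $\wt B$.

Suppose that $W_1\ne\wt W$. Then $W_1$ has an endpoint $w\in\wt B\setminus N$, and $w$ is fixed by $g$. The point $w$ is not in $\Int\wt L_0$, which is contained in $N$. It is not in $\Int\wt L_m$ for $m\neq0$, since that open set misses $N$. So $w$ lies over $R$, and Claim 2 gives $\det Dg(w)>1$. This is impossible on $\wt W$. Hence $\wt W=W_1$ is a compact subset of $\wt B$.

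For each $n\ge n_1$ in the subsequence, there is $\delta_n\in\pi_1(S)$ with $\delta_nz_n\in\wt W$. This point is fixed by $g$, because $g$ preserves $\wt W$ and $\wt W$ projects injectively to $S$. Therefore $\delta_n\in H$. So $HF_0^nz$ meets $\wt W$ for infinitely many $n\geq0$, contrary to Lemma \ref{lem:return}. This proves Theorem \ref{thm:main}. \qed

\section{Theorem \ref{thm:main} vs.\ the earlier obstructions}\label{sec:compare}

\noindent We first deduce the other two statements of the introduction, and then compare them with what was known.

\subsection{Applications of Theorem \ref{thm:main}}

\begin{proof}[Proof of Corollary \ref{cor:flat}]
The class $t\in\pi_1(M)$ of a circle fiber is central. If the Euler number is $e\neq0$, then $t^e$ is a product of commutators. In a flat structure, a nonzero power of the holonomy $T$ of $t$ therefore lies in $[Z(T),Z(T)]$. By Theorem \ref{thm:main}, the class of $T$ has finite order.
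\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:push}]
The circle fiber $t$ of $T^1\Sigma$ is sent to a Dehn twist about $\partial\Sigma^\circ$ or to its inverse. This has infinite order in $\Mod(S)$, because the capping surface has positive genus. The Euler number of $T^1\Sigma$ is nonzero. By Lemma \ref{lem:transfer}, every finite-index subgroup $G$ has a nonzero power of $t$ in $[G,G]$. So a realization of handle pushing on $G$ would contradict Theorem \ref{thm:main}.

Now suppose disk pushing were realized on $G$. Parkhe \cite[Theorem 1 and Remark 2]{Pa} proved that two $C^r$ actions that agree along a boundary can be glued to a $C^r$ action, after conjugating each by a homeomorphism that only reparametrizes a collar. Such a conjugation does not change mapping classes. Gluing to the trivial action on a one-holed torus would realize handle pushing on $G$.
\end{proof}

\subsection{Comparison with other obstructions}

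Morita's obstruction \cite{Mo} is a characteristic class of degree $6$, so it vanishes on the group $\pi_1(T^1\Sigma)$. More generally, Nariman \cite{Na} showed that in fiber genus at least $6$ every surface bundle over a $3$-manifold is cobordant to a flat one. In that range no cobordism invariant of the bundle can prove Corollary \ref{cor:flat}. The argument of \cite{BCS} needs a global fixed point, and that of \cite{CM} needs an invariant area. We assume neither.

The closest analogue of Claim 1 is one-dimensional. If a diffeomorphism of a compact interval commutes with one that has no interior fixed point, then it has no hyperbolic interior fixed point, since the translates of such a point would accumulate. Arguments of this kind obstruct smooth actions on the interval; see \cite{Ca}. On a surface, the fixed points that we can force may have a neutral direction. Claims 2--4 deal with that case, and they are where the twisting across $B$ is used.

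\begin{thebibliography}{FLP}

\bibitem[AMS]{AMS} H. Abels, G. Margulis and G. Soifer, {\em Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995).

\bibitem[At]{At} G. Atkinson, {\em Recurrence of co-cycles and random walks}, J. London Math. Soc. 13 (1976).

\bibitem[BCS]{BCS} M. Bestvina, T. Church and J. Souto, {\em Some groups of mapping classes not realized by diffeomorphisms}, Comment. Math. Helv. 88 (2013).

\bibitem[BH]{BH} M. Bridson and A. Haefliger, {\em Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Ca]{Ca} D. Calegari, {\em Nonsmoothable, locally indicable group actions on the interval}, Algebr. Geom. Topol. 8 (2008).

\bibitem[CM]{CM} L. Chen and V. Markovic, {\em Non-realizability of the Torelli group as area-preserving homeomorphisms}, arXiv:1904.09490.

\bibitem[FLP]{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, {\em Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

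\bibitem[FH1]{FH1} J. Franks and M. Handel, {\em Periodic points of Hamiltonian surface diffeomorphisms}, Geom. Topol. 7 (2003).

\bibitem[FH2]{FH2} J. Franks and M. Handel, {\em Entropy zero area preserving diffeomorphisms of $S^2$}, Geom. Topol. 16 (2012).

\bibitem[Gh]{Gh} \'E. Ghys, {\em Groups acting on the circle}, Enseign. Math. 47 (2001).

\bibitem[Ha]{Ha} M. Handel, {\em Commuting homeomorphisms of $S^2$}, Topology 31 (1992).

\bibitem[Iv]{Iv} N. Ivanov, {\em Subgroups of Teichm\"uller modular groups}, Amer. Math. Soc., 1992.

\bibitem[Ka]{Ka} A. Katok, {\em Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[LC]{LC} P. Le Calvez, {\em Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer}, Publ. Math. IH\'ES 102 (2005).

\bibitem[LT]{LT} P. Le Calvez and F. Tal, {\em Forcing theory for transverse trajectories of surface homeomorphisms}, Invent. Math. 212 (2018).

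\bibitem[MT]{MT} K. Mann and B. Tshishiku, {\em Realization problems for diffeomorphism groups}, arXiv:1802.00490.

\bibitem[Mg]{Mg} G. Margulis, {\em Free subgroups of the homeomorphism group of the circle}, C. R. Acad. Sci. Paris 331 (2000).

\bibitem[Mk]{Mk} V. Markovic, {\em Realization of the mapping class group by homeomorphisms}, Invent. Math. 168 (2007).

\bibitem[MM]{MM} H. Masur and Y. Minsky, {\em Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[Ma]{Ma} S. Matsumoto, {\em Prime end rotation numbers of invariant separating continua of annular homeomorphisms}, Proc. Amer. Math. Soc. 140 (2012).

\bibitem[Mo]{Mo} S. Morita, {\em Characteristic classes of surface bundles}, Invent. Math. 90 (1987).

\bibitem[Na]{Na} S. Nariman, {\em Stable homology of surface diffeomorphism groups made discrete}, Geom. Topol. 21 (2017).

\bibitem[Pa]{Pa} K. Parkhe, {\em Smooth gluing of group actions and applications}, arXiv:1210.2325.

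\bibitem[Ru]{Ru} D. Ruelle, {\em An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978).

\bibitem[Sh]{Sh} M. Shub, {\em Global stability of dynamical systems}, Springer, 1987.

\end{thebibliography}

\end{document}
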